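# On superconvergence of sums of group generators with few relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The normalized sum of $d$ generators of a group is shown to superconverge to the semicircle law when the group has at most $c\sqrt d$ defining relations, whatever these relations are. In particular, the Cayley graph of such a group has purely absolutely continuous spectrum. The order $\sqrt d$ and the rate of convergence are optimal.

## 1. Introduction

Normalized sums of bounded free random variables approach the semicircle law in a very strong sense. Bercovici and Voiculescu [4] found that after finitely many steps the law of the sum has a density, analytic inside its support, and that both the density and the support converge. They called this *superconvergence*. Kargin [14] estimated the rate for the support, allowing the summands to have different laws. The oldest example is the sum of the generators of a free group and their inverses. It is the adjacency operator of a regular tree, whose spectral measure goes back to Kesten [15].

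The proofs of superconvergence rest on Voiculescu's addition formula [21], and therefore on exact freeness. A single relation among the generators invalidates that formula. Weak convergence survives, but it says nothing about singular spectrum, gaps or outliers.

We show that superconvergence survives as well, and we find the order of the number of relations that it tolerates. If a group has $k$ generators and $m$ relators, with $m+1\le c\sqrt k$, then the spectrum of its Cayley graph is an interval, and the spectral measure has an analytic density with square-root edges. Nothing is assumed about the length or the form of the relators. The group need not be hyperbolic or torsion-free, and its word problem may be unsolvable. The hypothesis that is really used is a lower bound on the first $\ell^2$-Betti number.

The spectral type of a Cayley graph is known in few cases; see the account in [5]. Absolute continuity has been obtained mainly from exact formulas, for instance for abelian groups, free groups [1] and groups acting on triangle buildings [8]. Lamplighter groups can have pure point spectrum [11]. Spectra of one-relator groups were studied in [9]. For torsion-free one-relator groups the spectrum is connected [2] and there are no eigenvalues [12]. More recently, Bordenave [5] proved a logarithmic modulus of continuity under an indicability condition, and Nachmias [20] excluded eigenvalues for regular hyperbolic tilings. For hyperbolic groups, Gouëzel [10] showed that return probabilities decay like $\rho^n n^{-3/2}$, which describes the edge of the spectrum.

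Outside the exactly solvable cases, these results do not exclude singular continuous spectrum. Bordenave [5] points to the lack of methods for proving absolute continuity, and two-sided bounds on the density are the main hypothesis of the quantum mixing theorems in [6]. Our method replaces the addition formula by a closed equation for the resolvent, written as a sum over simple paths, and counts these paths with a random spanning forest. It uses three known ingredients: the determinant formula for loop-erased walks [16], the transfer current theorem [3, 7], and the passage from an analytic $K$-function to a density, which is the idea of [4].

Section 2 states the results and gives examples of their sharpness. Section 3 collects the tools, and Section 4 contains the proofs.

## 2. Main theorem

Let $\Gamma$ be a group with a finite generating set $S=S^{-1}$, where $1\notin S$, and put $d=|S|$. The Cayley graph joins $x$ to $sx$ for $s\in S$. Let $\lambda$ be the left regular representation on $\ell^2(\Gamma)$. The operators $\lambda(s)$ are noncommutative random variables with respect to the expectation $E(A)=\langle A\delta_1,\delta_1\rangle$. We study the self-adjoint sum
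$$
X=\sum_{s\in S}a_s\lambda(s),\qquad a_{s^{-1}}=\overline{a_s},
$$
and write $v=\sum_s|a_s|^2>0$ and $L=\max_s|a_s|$. The law of $X$ is its spectral measure at $\delta_1$. If all $a_s=1$, then $X$ is the adjacency operator, $v=d$ and $L=1$.

For any graph, let $\mathcal H$ be the Hilbert space with one orthonormal basis vector $\chi_e$ for each edge, where reversing the orientation of $e$ changes the sign of $\chi_e$. The *cycle space* $\mathcal Z\subset\mathcal H$ is the closed span of the sums $\sum_{e\in\gamma}\chi_e$ over closed walks $\gamma$. In a Cayley graph, a closed subspace invariant under right translations, with orthogonal projection $\Pi$, has the *von Neumann dimension*
$$
\frac12\sum_{s\in S}\langle\Pi\chi_{(1,s)},\chi_{(1,s)}\rangle. \tag{1}
$$

**Definition 1.** The *defect* $r$ of $(\Gamma,S)$ is the von Neumann dimension of $\mathcal Z$.

The defect vanishes exactly when the Cayley graph is a tree. If $\Gamma$ is presented by generators $g_1,\dots,g_k$ and $m$ relators, and $S=\{g_i^{\pm1}\}\setminus\{1\}$, then
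$$
r\le m; \tag{2}
$$
see Section 3. For infinite $\Gamma$ one has
$$
r=\frac d2-1-\beta_1^{(2)}(\Gamma), \tag{3}
$$
where $\beta_1^{(2)}$ is the first $\ell^2$-Betti number [17, 18]. By [19], $1+\beta_1^{(2)}(\Gamma)$ is the non-microstates free entropy dimension of the generators. Thus, if $S$ has no involutions, $r$ is the amount by which this dimension falls short of its value for free generators.

**Definition 2.** A probability measure is *$\varepsilon$-semicircular* if it has a density
$$
h(t)\sqrt{(t-t_-)(t_+-t)}\;\mathbf 1_{[t_-,t_+]}(t),
$$
where $h$ is positive and real-analytic on the closed interval $[t_-,t_+]$, and
$$
|t_-+2|+|t_+-2|+\max_{[t_-,t_+]}\Big|h-\frac1{2\pi}\Big|\le\varepsilon .
$$

**Theorem 1.** *There are absolute constants $0<c\le 1/2$ and $C$ with the following property. If*
$$
(r+1)L\le c\sqrt v,
$$
*then the law of $X/\sqrt v$ is $\varepsilon$-semicircular, with*
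$$
\varepsilon=C\Big(\frac{L^2}{v}+\frac{r^2L^3}{v^{3/2}}\Big).
$$

**Corollary.** *Let $\Gamma$ be presented by $k$ generators and $m$ relators, where $m+1\le c\sqrt k$. Then the adjacency operator of its Cayley graph has purely absolutely continuous spectrum. The spectrum is an interval with endpoints $\pm2\sqrt d+O(1)$. The probability that simple random walk is at its starting point at time $2n$ has a complete asymptotic expansion*
$$
\rho^{2n}n^{-3/2}\big(b_0+b_1n^{-1}+b_2n^{-2}+\cdots\big),\qquad b_0>0,
$$
*where $\rho$ is the spectral radius of the walk.*

**Remark 1.** The corollary covers every one-relator group with sufficiently many generators. We have not optimized $c$, and the number of generators that the proof requires is large.

**Remark 2.** Throughout the range of the theorem, $\varepsilon=O(L/\sqrt v)$. For equal weights this is the rate $d^{-1/2}$ that [14] gives for the support of a free sum.

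**Example 1** (*Free group*). Take a free basis with its inverses, and $a_s=1$. Then $r=0$, and the fourth moment of $X/\sqrt d$ is $2-1/d$. The third and fourth moments of an $\varepsilon$-semicircular law are $O(\varepsilon)$ and $2+O(\varepsilon)$. Hence the first term of $\varepsilon$ cannot be improved.

**Example 2** (*A finite free factor*). Let $\Gamma=\mathbb Z_q*F_k$. Let $S$ consist of all nontrivial elements of $\mathbb Z_q$ and a symmetrized basis of $F_k$, and take $a_s=1$. These generators need at most $q-1$ relators. The Cayley graph consists of copies of the complete graph $K_q$ joined in a tree-like way, so $r=(q-1)(q-2)/(2q)$. We have
$$
\|X\|\ge q-1\ge2r,\qquad E(X^3)=(q-1)(q-2)\ge4r^2 .
$$
By the first inequality, the support of $X/\sqrt d$ leaves $(-4,4)$ when $r\ge2\sqrt d$. So the hypothesis of Theorem 1 is sharp up to the value of $c$. By the second inequality, the second term of $\varepsilon$ cannot be improved.

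Many more relations are allowed if they are spread evenly over the edges. The next statement uses the free uniform spanning forest, which is recalled in Section 3.

**Theorem 2.** *For every $\alpha>0$ there is a $d_0$ with the following property. Suppose that a connected vertex-transitive graph has finite degree $d\ge d_0$, and that each edge belongs to the free uniform spanning forest with probability at least $1/2+\alpha$. If $A$ is the adjacency operator, then the spectral measure of $A/\sqrt d$ at any vertex is $Cd^{-2\alpha}$-semicircular.*

**Example 3** (*Doubled tree*). Let $\Gamma=F_k\times\mathbb Z_2$, and let $S$ be the product of a symmetrized basis with $\mathbb Z_2$. The graph is edge-transitive and $\beta_1^{(2)}=(k-1)/2$. By (3) and Proposition 2 below, each edge lies in the forest with probability $1-2r/d=(k+1)/(4k)$. The function $\delta_{(x,0)}-\delta_{(x,1)}$ is an eigenfunction. So the constant $1/2$ in Theorem 2 cannot be replaced by any constant below $1/4$.

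## 3. Preliminary results

All graphs below are simple, connected and of bounded degree. A *simple path* $\gamma:x\to y$ of length $|\gamma|=n\ge1$ is a walk $x=\gamma_0,\gamma_1,\dots,\gamma_n=y$ with distinct vertices, except that $\gamma_n=\gamma_0$ is allowed when $n\ge3$. Thus the simple paths from $x$ to $x$ are the oriented cycles through $x$.

**Proposition 1** ([17], Chapter 1). *The dimension (1) is preserved by bounded invertible operators on $\mathcal H$ that commute with right translations. The closed span of the translates of $m$ finitely supported vectors has dimension at most $m$.*

A word that is trivial in $\Gamma$ is freely equal to a product of conjugates of relators and their inverses. Hence the translates of the $m$ closed walks traced by the relators span $\mathcal Z$. This proves (2).

By *conductances* we mean numbers $\omega_e$ on the unoriented edges, bounded below by a positive constant, whose sum over the edges at each vertex is $1$. Define $J\chi_e=\omega_e^{-1/2}\chi_e$. Let $\Pi_\omega$ be the orthogonal projection onto $J\mathcal Z$, and put
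$$
p_e=\langle\Pi_\omega\chi_e,\chi_e\rangle\in[0,1].
$$

**Proposition 2** (Transfer current theorem; [7] and [3], Theorem 7.8). *There is a random set of edges $\mathfrak F$, containing no cycle, such that for distinct edges $e_1,\dots,e_n$,*
$$
\mathbb P(e_1,\dots,e_n\in\mathfrak F)=\det\big[\langle(I-\Pi_\omega)\chi_{e_i},\chi_{e_j}\rangle\big]_{i,j=1}^n .
$$

The set $\mathfrak F$ is the *free spanning forest*. For constant conductances it is called the free uniform spanning forest.

For a compactly supported probability measure $\mu$, let $G(z)=\int(z-t)^{-1}\mu(dt)$ be the Cauchy transform. The *$K$-function* is the inverse of $G$ near $z=\infty$. It is defined in a punctured neighborhood of $0$, and equals $1/u+u$ for the standard semicircle law. The following is a quantitative form of the argument of Bercovici and Voiculescu [4].

**Lemma 1.** *Suppose that $\varphi(u)=K(u)-1/u-u$ extends holomorphically to $|u|<6$ and that $|\varphi|\le\eta$ there. If $\eta$ is below an absolute constant, then $\mu$ is $O(\eta)$-semicircular.*

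*Proof.* The Taylor coefficients of $\varphi$ are real, and $|\varphi'|\le\eta$ for $|u|\le4$. Hence, for nonreal $u$ in this disc,
$$
\operatorname{Im}K(u)=(1-|u|^{-2}+\theta)\operatorname{Im}u,\qquad|\theta|\le\eta. \tag{4}
$$
Let $\Omega$ be the component of $\{z:\operatorname{Im}z>0,\ |G(z)|<4\}$ that contains all large $z$ in the upper half-plane. On $\Omega$ we have $K(G(z))=z$. Since $\operatorname{Im}G(z)<0$, formula (4) gives $|G(z)|^{-2}>1-\eta$, and so $|G|<2$ on $\Omega$. Therefore $\Omega$ is also closed in the upper half-plane, and coincides with it.

Since $G$ is bounded, $\mu$ is absolutely continuous, with density $-\pi^{-1}\operatorname{Im}G(t+i0)$. If $u=G(t+i0)$ is not real, then $K(u)=t$, and (4) gives $|u|=1+O(\eta)$. It follows that $|t|\le2+O(\eta)$. So $\mu$ is supported in $(-3,3)$.

For $|z|\le3$, write $K(u)=z$ as
$$
f_z(u):=u^2-zu+1+u\varphi(u)=0.
$$
For $|u|\ge4$ we have $|u^2-zu+1|\ge3$. By Rouché's theorem, $f_z$ has exactly two zeros $u_1,u_2$ in $|u|<4$. The power sums
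$$
u_1^j+u_2^j=\frac1{2\pi i}\oint_{|u|=4}u^j\frac{f_z'(u)}{f_z(u)}\,du,\qquad j=1,2,
$$
are holomorphic near $\{|z|\le3\}$ and real for real $z$. They differ by $O(\eta)$ from their values for $\varphi=0$. Consequently,
$$
Q(z):=(u_1-u_2)^2=z^2-4+O(\eta).
$$
By Rouché's theorem again, $Q$ has exactly two zeros $t_\pm=\pm2+O(\eta)$ in $|z|\le3$. They are real by symmetry. The quotient $Q(z)/((z-t_-)(z-t_+))$ is $1+O(\eta)$ on $|z|=3$, and hence inside. Let $q=1+O(\eta)$ be its holomorphic square root.

For $\operatorname{Im}z>0$, the number $G(z)$ is one of $u_1,u_2$, so $(2G-u_1-u_2)^2=Q$. Letting $z\to t\in(-3,3)$, we find that the density is $(2\pi)^{-1}q(t)\sqrt{(t-t_-)(t_+-t)}$ on $[t_-,t_+]$ and zero elsewhere. $\square$

Now let $X$ be a Hermitian matrix indexed by the vertices of a graph, with bounded entries that vanish unless the two vertices are adjacent. Put $R_z=(z-X)^{-1}$. For a simple path $\gamma$, let $X(\gamma)=\prod_iX(\gamma_{i-1},\gamma_i)$. For a matrix $R$, let $R[\gamma]$ be its principal submatrix on the vertices of $\gamma$. The next identity is the classical decomposition of walks according to their loop erasures [16].

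**Lemma 2.** *For $x\ne y$,*
$$
R_z(x,y)=\sum_{\gamma:x\to y}X(\gamma)\det R_z[\gamma], \tag{5}
$$
*where the sum over simple paths converges absolutely and uniformly for large $|z|$.*

*Proof.* For a finite set $U$ of vertices, let $R^U$ be the resolvent of the restriction of $X$ to the complement of $U$. Block inversion gives, for distinct $x,y\notin U$,
$$
R^U(x,y)=R^U(x,x)\sum_{x'\notin U\cup\{x\}}X(x,x')R^{U\cup\{x\}}(x',y).
$$
Iterate this formula, starting from $U=\varnothing$ and stopping when $y$ is reached. Let $B$ bound the absolute row sums of $X$, and let $|z|>3B$. Then all entries of all $R^U$ are at most $1/(2B)$ in modulus. So the terms of length $n$, and the remainder after $n$ steps, contribute $O(2^{-n})$. We obtain a sum over simple paths, in which $\gamma$ has the weight
$$
X(\gamma)\prod_{i=0}^{|\gamma|}R^{\{\gamma_0,\dots,\gamma_{i-1}\}}(\gamma_i,\gamma_i).
$$
The matrix $R^U$ is the Schur complement of the $U\times U$ block of $R_z$. Hence the factors in this product are the successive pivots of $R_z[\gamma]$, and their product is its determinant. $\square$

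## 4. Proof of Theorems 1 and 2

The proof has two parts.

1. A forest contains at most one simple path between two given vertices. If the cycle space is small, each simple path lies in the free spanning forest with a probability that is not too small. So there are few such paths.

2. All diagonal entries of the resolvent are equal to $u=G(z)$. With $u$ as the independent variable, (5) becomes a closed equation for the off-diagonal entries. If there are few simple paths, the equation can be solved in a large disc, and Lemma 1 applies.

We begin with an inequality that holds in every graph.

**Lemma 3.** *For any conductances and any vertices $x,y$, possibly equal,*
$$
\sum_{\gamma:x\to y}6^{-|\gamma|}\prod_{e\in\gamma}\omega_e^{\,p_e}\le1,
$$
*where the sum is over simple paths.*

With the exponent $1$ in place of $p_e$, the product would be the probability that the random walk follows $\gamma$. The gain comes from the edges with small $p_e$.

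*Proof.* Fix $\gamma$, with edges $e_1,\dots,e_n$ oriented along it. Let $Y$ be the $n\times n$ matrix in Proposition 2, so that $0\le Y\le I$. Put
$$
\Lambda=\operatorname{diag}(\omega_{e_1},\dots,\omega_{e_n}),\qquad M=\Lambda^{-1/2}Y\Lambda^{-1/2}.
$$

First we estimate $\det(Y+\Lambda)$. The logarithm is operator monotone, and both $Y$ and $I-Y$ are positive semidefinite. Therefore
$$
\begin{aligned}
\log\det(Y+\Lambda)&=\operatorname{tr}\big[Y\log(Y+\Lambda)\big]+\operatorname{tr}\big[(I-Y)\log(Y+\Lambda)\big]\\
&\ge\operatorname{tr}[Y\log Y]+\operatorname{tr}\big[(I-Y)\log\Lambda\big].
\end{aligned}
$$
If $Y$ is singular, one compares $Y+\Lambda$ with $Y+\epsilon I$ in the first term and lets $\epsilon\to0$. The diagonal entries of $I-Y$ are the $p_{e_i}$, and $t^t\ge2/3$ on $[0,1]$. Hence
$$
\det(Y+\Lambda)\ge(2/3)^n\prod_{e\in\gamma}\omega_e^{\,p_e}. \tag{6}
$$

Next we compare this determinant with a probability. For $f\in\ell^2$ on the vertices, define
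$$
\nabla f=\sum_e\sqrt{\omega_e}\,\big(f(e^+)-f(e^-)\big)\chi_e,
$$
where each edge is taken once, oriented from $e^-$ to $e^+$. Then $\|\nabla f\|^2\le2\|f\|^2$, and $\nabla f$ is orthogonal to $J\mathcal Z$. Thus $\nabla\nabla^*\le2(I-\Pi_\omega)$. Since $\nabla^*\chi_e=\sqrt{\omega_e}(\delta_{e^+}-\delta_{e^-})$, this gives
$$
M\ge\Delta/2, \tag{7}
$$
where $\Delta$ is the Gram matrix of the vectors $\delta_{\gamma_i}-\delta_{\gamma_{i-1}}$. The same inequality then holds for the ordered eigenvalues. The diagonal entries of $\Delta$ equal $2$, so Hadamard's inequality gives $\det(\Delta+2I)\le4^n$.

Suppose that $x\ne y$. Then $\det\Delta=n+1$, and (7) implies
$$
\frac{\det(Y+\Lambda)}{\det Y}=\det(I+M^{-1})\le\frac{\det(\Delta+2I)}{\det\Delta}\le4^n .
$$
Together with (6), this yields
$$
\mathbb P(\gamma\subset\mathfrak F)=\det Y\ge6^{-n}\prod_{e\in\gamma}\omega_e^{\,p_e}.
$$
The events $\{\gamma\subset\mathfrak F\}$ for different simple paths from $x$ to $y$ are disjoint. Summing over $\gamma$ proves the claim.

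Suppose that $x=y$. Then $\sum_i\omega_{e_i}^{-1/2}\chi_{e_i}\in J\mathcal Z$, so $M$ annihilates the constant vector. The matrix $\Delta$ is the Laplacian of an $n$-cycle. By (7), the kernel of $M$ consists of the constants only. Write $\det'$ for the product of the nonzero eigenvalues. Every principal minor of $M$ of order $n-1$ equals $\det'M/n$, and $\det'\Delta=n^2$. By (7),
$$
\frac{\det(I+M)}{\det'M}\le\frac{\det(\Delta+2I)}{2\det'\Delta}\le\frac{4^n}{2n^2}.
$$
Consequently,
$$
\omega_{e_n}\mathbb P(e_1,\dots,e_{n-1}\in\mathfrak F)=\frac{\det\Lambda\,\det'M}{n}\ge4^{-n}\det(Y+\Lambda)\ge6^{-n}\prod_{e\in\gamma}\omega_e^{\,p_e}.
$$
For a fixed last edge $e_n$, the events on the left are disjoint for different cycles. The conductances of the possible last edges add up to $1$. Summing completes the proof. $\square$

We now choose the conductances so that the degree disappears from this estimate.

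**Lemma 4.** *In a Cayley graph with defect $r$, put $D=2r+1$. For any $x,y$ and $n\ge1$, there are at most $10^nD^{n-1}$ simple paths of length $n$ from $x$ to $y$.*

*Proof.* Consider conductances that give the edge $\{x,sx\}$ a value $\omega_s=\omega_{s^{-1}}$ independent of $x$. Then $J$ commutes with right translations, and $p_e=p_s(\omega)=p_{s^{-1}}(\omega)$ depends only on the label of $e$. By (1) and Proposition 1,
$$
\sum_{s\in S}p_s(\omega)=2r. \tag{8}
$$
The projection onto $J\mathcal Z$ depends continuously on the invertible operator $J$. Therefore
$$
\omega\longmapsto\Big(\frac{p_s(\omega)+1/d}{D}\Big)_{s\in S}
$$
is a continuous map of the compact convex set $\{\omega:\omega_s=\omega_{s^{-1}}\ge1/(dD),\ \sum_s\omega_s=1\}$ into itself. By Brouwer's theorem it has a fixed point. At this point $\omega_s\ge p_s/D$, and so
$$
\omega_s^{\,p_s}\ge\tfrac23D^{-p_s}. \tag{9}
$$

Call $s$ *heavy* if $p_s>1/2$ and *light* otherwise. By (8), there are at most $2D$ heavy labels.

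If a path of length $n$ has at least two light steps, then $\sum_{e\in\gamma}p_e\le n-1$. By (9), its term in Lemma 3 is at least $9^{-n}D^{1-n}$. There are thus at most $9^nD^{n-1}$ such paths.

In any other path, all steps except possibly one are heavy. Choose the exceptional position and the labels of the other steps. The remaining label is then determined by $x$ and $y$. This gives at most $n(2D)^{n-1}$ paths. Finally, $9^n+n2^{n-1}\le10^n$. $\square$

The forest also provides a first bound on the norm. It is obtained by averaging the standard bound for trees, which is the analogue of Voiculescu's norm inequality [21].

**Lemma 5.** *Let $X$ be a Hermitian matrix supported on the edges of a graph, with $\sum_y|X(x,y)|^2\le1$ for all $x$. For any conductances, the matrix with entries $|X(x,y)|(1-p_{\{x,y\}})$ on the edges has norm at most $2$.*

*Proof.* Choose a root in each tree of $\mathfrak F$. Put $T(x,y)=|X(x,y)|$ if $y$ is the parent of $x$, and $T(x,y)=0$ otherwise. Each row of $T$ has at most one nonzero entry, and each column has Euclidean norm at most $1$. So $\|T\|\le1$. The matrix in the statement is the expectation of $T+T^*$. $\square$

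We turn to the second part of the proof. Let $X$ be a Hermitian matrix supported on the edges of a graph. Write $|X|$ for the matrix of the absolute values of its entries, and put
$$
w_n(x,y)=\sum_{\gamma:x\to y,\ |\gamma|=n}|X(\gamma)|,
$$
where the sum is over simple paths.

**Condition A.** The numbers $0<\ell\le\kappa\le1/3000$ and the matrix $X$ satisfy:

- (i) for every $j$, the entry $X^j(x,x)$ does not depend on $x$, and $X^2(x,x)=1$;
- (ii) $\big\||X|\big\|\le4$;
- (iii) $w_n(x,y)\le\ell\kappa^{n-1}$ for all $x,y$ and all $n\ge1$.

By (i), all vertices have the same spectral measure $\mu$. Let $G$ and $K$ be its Cauchy transform and $K$-function. For small $u\ne0$ the diagonal entries of $R_{K(u)}$ equal $u$, so we can write
$$
R_{K(u)}=u\big(I+P(u)\big),
$$
where $P$ has zero diagonal. The entries of $P$ are holomorphic near $0$ and vanish at $0$. Identity (5) becomes $P=\Phi(P)$, where $\Phi(P)$ has zero diagonal and
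$$
\Phi(P)(x,y)=\sum_{\gamma:x\to y}u^{|\gamma|}X(\gamma)\det\big(I+P[\gamma]\big),\qquad x\ne y. \tag{10}
$$

**Lemma 6.** *Under Condition A, the entries of $P$ extend holomorphically to $|u|<6$. In this disc, $P=\Phi(P)$ and $|P(x,y)|\le24\ell$. Moreover, $|\det(I+P[\gamma])|\le2^{|\gamma|}$ for every simple path $\gamma$ with distinct endpoints.*

*Proof.* Put $W=\sum_{n\ge1}12^nw_n$. By (iii), all entries of $W$ are at most $24\ell$.

Let $W^{(2)}$ be the matrix with entries $W(x,y)^2$. In a product $w_n(x,y)w_j(x,y)$ with $n\le j$, we bound the first factor by $|X|^n(x,y)$ and the second by $\kappa^j$. This gives the entrywise inequality
$$
W^{(2)}\le2\sum_{n\ge1}12^n|X|^n\sum_{j\ge n}(12\kappa)^j\le4\sum_{n\ge1}(144\kappa)^n|X|^n .
$$
By (ii), it follows that
$$
\|W^{(2)}\|\le4\sum_{n\ge1}(576\kappa)^n\le1. \tag{11}
$$

Let $P'$ be any matrix with zero diagonal and $|P'|\le W$ entrywise. Let $\gamma$ have $n+1\ge2$ distinct vertices. Testing (11) on the indicator of these vertices shows that $\sum_{i,j}|P'(\gamma_i,\gamma_j)|^2\le n+1$. So the squared Euclidean norms of the rows of $I+P'[\gamma]$ have average at most $2$. By Hadamard's inequality and the inequality between arithmetic and geometric means,
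$$
\big|\det(I+P'[\gamma])\big|\le2^{(n+1)/2}\le2^n. \tag{12}
$$
Hence, for $|u|<6$, the series defining $\Phi(P')$ is dominated term by term by the series for $W$. In particular, $|\Phi(P')|\le W$.

Define $P_0=0$ and $P_{j+1}=\Phi(P_j)$. By induction, the entries of $P_j$ are holomorphic in $|u|<6$ and $|P_j|\le W$.

Every term of (10) contains a factor $u$. So the Taylor coefficients of $\Phi(P')$ of order $j+1$ depend only on the coefficients of $P'$ of order at most $j$. Since $P=\Phi(P)$ near $0$, induction shows that $P_j$ and $P$ have the same Taylor coefficients through order $j$.

By Cauchy's estimates, each entry of $P_j$ therefore converges locally uniformly in $|u|<6$ to an extension of the corresponding entry of $P$. The limit satisfies $|P|\le W$, and hence (12). The equation $P=\Phi(P)$ follows by dominated convergence. $\square$

This gives a general criterion for superconvergence that does not involve freeness or a group.

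**Theorem 3.** *There are absolute constants $\kappa_0>0$ and $C$ such that, if Condition A holds with $\kappa\le\kappa_0$, then $\mu$ is $C(\ell^2+\ell\kappa^2)$-semicircular.*

*Proof.* The diagonal entry of $(K(u)-X)R_{K(u)}=I$ at $x$ gives
$$
K(u)=\frac1u+\sum_yX(x,y)P(y,x).
$$
By Lemma 6, the function $\varphi(u)=K(u)-1/u-u$ extends holomorphically to $|u|<6$.

Substitute (10) for $P(y,x)$. The paths of length one contribute
$$
u\sum_y|X(x,y)|^2\big(1-P(x,y)P(y,x)\big),
$$
which differs from $u$ by at most $6(24\ell)^2$. A path of length $n\ge2$ from $y$ to $x$, preceded by the edge from $x$ to $y$, is a cycle of length $n+1$ through $x$. These paths contribute at most $12^nw_{n+1}(x,x)$ in modulus. Thus
$$
|\varphi(u)|\le6(24\ell)^2+\sum_{n\ge2}12^n\ell\kappa^n\le3456\,\ell^2+288\,\ell\kappa^2 .
$$
Since $\ell\le\kappa\le\kappa_0$, Lemma 1 applies if $\kappa_0$ is small enough. $\square$

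*Proof of Theorem 1.* Rescale so that $v=1$. The matrix $X(x,y)=a_{xy^{-1}}$ is invariant under right translations, so (i) holds.

Apply Lemma 5 with constant conductances. The matrix $|X|$ is the sum of the matrix in that lemma and a symmetric nonnegative matrix whose row sums are at most $2rL$, by (8). Hence $\||X|\|\le2+2rL\le4$, which is (ii).

By Lemma 4, $w_n(x,y)\le10^nD^{n-1}L^n$. So (iii) holds with
$$
\ell=10L,\qquad\kappa=10(2r+1)L\le20c .
$$
If $c$ is small enough, Theorem 3 applies. It remains to note that $\ell^2+\ell\kappa^2=O(L^2+r^2L^3)$. $\square$

*Proof of Theorem 2.* Put $X=A/\sqrt d$ and $\omega_e=1/d$. Vertex-transitivity gives (i). By assumption, $p_e\le1/2-\alpha$ for every edge, so Lemma 5 gives (ii). By Lemma 3, there are at most $(6d^{1/2-\alpha})^n$ simple paths of length $n$ with given endpoints. Therefore (iii) holds with $\ell=\kappa=6d^{-\alpha}$, and Theorem 3 applies when $d$ is large. $\square$

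*Proof of the Corollary.* The abelianization of $\Gamma$ has rank at least $k-m$, so $d\ge2(k-m)\ge k$. By (2), Theorem 1 applies to the adjacency operator, with $\varepsilon=O(d^{-1/2})$. All vectors $\delta_x$ have the same spectral measure, and they span $\ell^2(\Gamma)$. This proves the statements about the spectrum. The return probability at time $2n$ equals
$$
d^{-n}\int_{t_-}^{t_+}t^{2n}h(t)\sqrt{(t-t_-)(t_+-t)}\,dt .
$$
Since $h$ is analytic and positive at both endpoints, Watson's lemma gives the stated expansion, with $\rho=\max|t_\pm|/\sqrt d$. $\square$
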